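\documentclass{amsart}

\usepackage{mathpazo,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\title{Property of rapid decay for Helly groups and Garside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}

\DeclareMathOperator{\supp}{supp}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\begin{abstract}
  We prove that every Helly group has property RD. More generally, a
  finitely generated group acting cocompactly on a locally finite
  Helly graph has property RD if and only if a vertex stabilizer has
  it with respect to the restricted word-length.

  The same method applies to Garside groups with infinitely many
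  simple elements, provided that these form a lattice of bounded
  height. As a consequence, all Artin groups of spherical, Euclidean,
  or FC type have property RD.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A group has the property of rapid decay, or property RD, if the
operator norm of a function supported in a ball exceeds its
$\ell^2$-norm by a factor at most polynomial in the radius. The first
such inequality is due to Haagerup \cite{Haagerup} and concerns free
groups. Jolissaint \cite{Jolissaint} turned it into a general notion,
which then entered the work of Connes and Moscovici on the Novikov
conjecture \cite{CM} and of Lafforgue on the Baum--Connes conjecture
\cite{LafforgueBC}.

Most proofs of property RD assign to every triangle a center, for
which each side allows only polynomially many positions; see
\cite{Sapir}. This covers hyperbolic groups \cite{Harpe,Jolissaint},
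cubical groups \cite{CR}, and mapping class groups \cite{BM}. Groups
acting on buildings of type $\widetilde A_2$ require an additional
estimate, found in \cite{RRS}, extended in \cite{LafforgueRD}, and
recently revisited in \cite{BN}. Artin groups are one of the four
classes for which the survey \cite{Chatterji} lists property RD as
open. It is known for right-angled Artin groups \cite{CR}, for those
which embed in mapping class groups, such as the braid groups
\cite{BM}, and for many groups of large type \cite{CHR}.

A connected graph is \emph{Helly} if every family of pairwise
intersecting balls has a common vertex, and a \emph{Helly group} is a
group acting properly and cocompactly on a locally finite Helly graph.
Hyperbolic groups, cocompactly cubulated groups, and finitely
presented graphical $C(4)$--$T(4)$ groups are Helly
\cite[Theorem 1.1]{Helly}. By the main theorem of Huang and Osajda
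\cite{HO}, so are Artin groups of type FC and weak Garside groups of
finite type. The latter include spherical Artin groups, braid groups
of well-generated complex reflection groups, and fundamental groups of
complements of complexified finite simplicial arrangements.

The purpose of this paper is to prove property RD for all Helly
groups. To allow infinite stabilizers as well, we adapt the theorem of Garncarek \cite{Garncarek}, by
which a compactly generated extension has property RD if the quotient
has it, and the kernel has it with respect to the restricted length.
His proof, which refines that of Jolissaint, identifies the group with
a product through a cross-section of controlled length, and estimates
the convolution one fiber at a time. We apply this idea to the
stabilizer of a vertex $p$, which need not be normal, and to the part
of a convolution power $f^k$ coming from paths that determine $p$ up
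to polynomially many choices.

It then remains to show that, for some $p$ and a bounded $k$, this
part carries a polynomial fraction of the norm. This step is new, and
it replaces the centers of triangles. We move a base vertex towards
all the paths at once. If the paths disagree about the direction too
often, we concatenate those which disagree. The Helly property
guarantees that each disagreement stays visible in the unit ball
around the moving vertex, so the number of concatenations is bounded.
A variant of the argument works for Garside groups of infinite type,
and gives property RD for Euclidean Artin groups. The problem for
general Artin groups is not settled here.

In Section~\ref{sec:property-rd} we fix the notation and reduce
property RD to an inequality for a finite matrix.
Section~\ref{sec:paths} contains the two analytic estimates, and
Section~\ref{sec:markings} the geometry of Helly graphs. They are
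combined in Section~\ref{sec:helly} into the proof of the main
theorem. Garside groups are treated in Section~\ref{sec:garside}, and
in Section~\ref{sec:final-remarks} we comment on the assumptions and
on related work.

\section{Property RD}
\label{sec:property-rd}

All groups are countable and discrete. A \emph{length} on $G$ is a
function $\ell\colon G\to[0,\infty)$ with $\ell(1)=0$,
$\ell(x^{-1})=\ell(x)$, and $\ell(xy)\leq\ell(x)+\ell(y)$. Its balls
may be infinite. For a finitely supported function $f$ on $G$ we write
$\ell(f)$ for the maximum of $\ell$ on $\supp f$, and $f^k$ for the
$k$-th convolution power, with $f^0=\delta_1$. The norm
$\norm{f}_{op}$ of $f$ in the regular representation is the norm of
the matrix $(f(x^{-1}y))_{x,y\in G}$ acting on $\ell^2(G)$. We say that
$G$ has \emph{property RD with respect to $\ell$} if for some $C,s>0$
all such $f$ satisfy
\begin{equation}
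  \norm{f}_{op}\leq C(1+\ell(f))^s\norm{f}_2.
\end{equation}
This passes to subgroups with the restricted length. On a finitely
generated group every length is bounded by a multiple of a
word-length. Hence property RD for one length implies it for all
word-lengths, and we then simply say that $G$ has \emph{property RD}.

Call $f$ \emph{admissible} if it is nonzero, nonnegative, finitely
supported, and $f(x^{-1})=f(x)$. Given an admissible $f$ and an
integer $L\geq2$, put
\begin{equation}
  \label{eq:F}
  F=\bigcup_{k=0}^L\supp f^k,
\end{equation}
and let $\lambda_L(f)>0$ be the norm of the finite matrix
$(f(x^{-1}y))_{x,y\in F}$.

\begin{lemma}
  \label{lem:reduction}
  Suppose that there exist $L\geq2$ and $C,s>0$ such that for every
  admissible $f$ one can find $k\in\{1,\dots,L\}$ with
  \begin{equation}
    \label{eq:goal}
    \lambda_L(f)^k\leq C(1+\ell(f))^s\norm{f^k}_2.
  \end{equation}
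  Then $G$ has property RD with respect to $\ell$.
\end{lemma}

\begin{proof}
  For $1\leq k\leq L$ the matrix defining $\lambda=\lambda_L(f)$ maps
  $f^{k-1}$ to $f^k$, so $\norm{f^k}_2\leq\lambda^{k-1}\norm{f}_2$.
  Thus \eqref{eq:goal} gives $\lambda\leq C(1+\ell(f))^s\norm{f}_2$, and
  \begin{equation}
    \norm{f^2}_2\leq\lambda\norm{f}_2\leq C(1+\ell(f))^s\norm{f}_2^2.
  \end{equation}
  The rest is standard. Applying this to the admissible functions
  $f^{2^j}$, we see that the numbers $m_j=\norm{f^{2^j}}_2^{2^{-j}}$
  satisfy
  \begin{equation}
    m_{j+1}\leq\bigl(2^{js}C(1+\ell(f))^s\bigr)^{2^{-j-1}}m_j.
  \end{equation}
  They converge to $\norm{f}_{op}$, because $f$ is self-adjoint and the
  canonical trace on the reduced $C^*$-algebra is faithful. Therefore
  $\norm{f}_{op}\leq2^sC(1+\ell(f))^s\norm{f}_2$. Finally, an arbitrary
  nonzero $f$ is dominated by the admissible function
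  $\abs{f(x)}+\abs{f(x^{-1})}$, whose $\ell^2$-norm is at most
  $2\norm{f}_2$.
\end{proof}

\section{Bundles of paths}
\label{sec:paths}

Fix an admissible function $f$. A \emph{path of length $k$} is a
sequence $\gamma=(x_0,\dots,x_k)$ in $G$ whose \emph{weight}
$\prod_{i=1}^kf(x_{i-1}^{-1}x_i)$ is positive. Left translations and
reversal preserve weights. If $\gamma'$ starts where $\gamma$ ends, we
write $\gamma\gamma'$ for the concatenation.

A \emph{bundle of length $k$} is a finite set $\Omega$ of paths of
length $k$ which is closed under reversal. Let $T_\Omega(x,y)$ be the
total weight of the paths in $\Omega$ from $x$ to $y$. This is a
symmetric matrix with nonnegative entries, and we denote its operator
norm by $\norm{\Omega}$. For instance, the paths of length $1$ in the
set \eqref{eq:F} form a bundle $\Omega_0$ with
$\norm{\Omega_0}=\lambda_L(f)$.

Our first estimate is an upper bound for bundles whose paths nearly
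determine a common point. It is modeled on
\cite[Remark 4.2 and Lemma 4.3]{Garncarek}. As there, the
cross-section has to take short values, so that only the restricted
length on the subgroup matters.

\begin{proposition}
  \label{prop:section}
  Let $G$ act on a set $X$. Suppose that to every path $\gamma$ of
  length $k$ there is assigned a set $S(\gamma)\subseteq X$ with at
  most $n$ elements, and that $S(g\gamma)=gS(\gamma)$ for all $g\in G$.
  Let $\Omega$ be a bundle of length $k$, and let $p\in X$ and
  $R,\kappa>0$ be such that
  \begin{enumerate}
  \item $p\in S(\gamma)$ for all $\gamma\in\Omega$,
  \item $\ell(x)\leq R$ for all entries $x$ of paths in $\Omega$,
  \item $\norm{\phi}_{op}\leq\kappa\norm{\phi}_2$ for every finitely
    supported function $\phi$ on the stabilizer $G_p$ with
    $\ell(\phi)\leq2R+k\ell(f)$.
  \end{enumerate}
  Then $\norm{\Omega}\leq\kappa n\norm{f^k}_2$.
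\end{proposition}

\begin{proof}
  For $q\in X$ let $K_q(x,y)$ be the total weight of all paths $\gamma$
  of length $k$ from $x$ to $y$ with $q\in S(\gamma)$. Then
  $T_\Omega\leq K_p$ entrywise, and
  \begin{equation}
    \label{eq:K}
    K_{gq}(gx,gy)=K_q(x,y),\qquad \sum_{q\in X}K_q(1,y)\leq nf^k(y).
  \end{equation}
  Put $H=G_p$, and let $Q$ be the finite set of cosets $Hx$ containing
  an endpoint of a path in $\Omega$. Choose a cross-section
  $\sigma\colon Q\to G$ with $\ell(\sigma(u))\leq R$, and identify the
  union of these cosets with $H\times Q$ by $(h,u)\mapsto h\sigma(u)$.
  The restriction of $K_p$ to this set is a block matrix indexed by
  $Q\times Q$, with
  \begin{equation}
    K_p(h\sigma(u),h'\sigma(v))=\phi_{uv}(h^{-1}h'),\qquad
    \phi_{uv}(h)=K_p(\sigma(u),h\sigma(v)).
  \end{equation}
  If $\phi_{uv}(h)\ne0$, then $\sigma(u)^{-1}h\sigma(v)\in\supp f^k$.
  Hence (3) applies to $\phi_{uv}$, and
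  \begin{equation}
    \norm{\Omega}^2\leq\sum_{u,v\in Q}\norm{\phi_{uv}}_{op}^2
    \leq\kappa^2\sum_{u\in Q}\sum_{y\in G}K_p(\sigma(u),y)^2
    =\kappa^2\sum_{y\in G}\sum_{u\in Q}K_{\sigma(u)^{-1}p}(1,y)^2.
  \end{equation}
  The points $\sigma(u)^{-1}p$ are pairwise distinct. By \eqref{eq:K},
  the last inner sum is therefore at most $n^2f^k(y)^2$.
\end{proof}

The second estimate will produce bundles to which
Proposition~\ref{prop:section} applies. It says that a bundle can be
subdivided many times at little cost, unless the concatenations of
paths from different parts have large norm.

\begin{lemma}
  \label{lem:splitting}
  Let $\mathcal P_0=\{\Omega\},\mathcal P_1,\dots,\mathcal P_\tau$ be
  successively finer partitions of a nonempty bundle $\Omega$ into
  bundles. Then at least one of the following holds.
  \begin{enumerate}
  \item Some $\Theta\in\mathcal P_\tau$ satisfies
    $\norm{\Theta}\geq\norm{\Omega}/2$.
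  \item For some $t<\tau$ and $\Theta\in\mathcal P_t$, the bundle
    $\Theta^\times$ of all concatenations $\gamma\gamma'$, where
    $\gamma,\gamma'\in\Theta$ lie in different parts of
    $\mathcal P_{t+1}$, satisfies
    $\norm{\Theta^\times}\geq\norm{\Omega}^2/(16\tau)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We may assume that $\tau\geq1$ and that (2) fails. Put
  $\varepsilon=1/(4\tau)$. We show by induction on $t$ that some
  $\Theta\in\mathcal P_t$ has
  $\norm{\Theta}\geq(1-2\varepsilon)^t\norm{\Omega}$. Since
  $(1-2\varepsilon)^\tau\geq1/2$, this will prove (1).

  Take such a $\Theta$ with $t<\tau$, and let $\Theta_i$ be the parts
  of $\mathcal P_{t+1}$ contained in it. Put
  $T_i=T_{\Theta_i}/\norm{\Theta}$ and $T=\sum_iT_i$. As (2) fails and
  $\norm{\Omega}\leq2\norm{\Theta}$, we have
  \begin{equation}
    \Bigl\lVert T^2-\sum_iT_i^2\Bigr\rVert
    =\frac{\norm{\Theta^\times}}{\norm{\Theta}^2}\leq\varepsilon.
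  \end{equation}
  By the Perron--Frobenius theorem there is a nonnegative unit vector
  $\xi$ with $T\xi=\xi$, and so
  $\sum_i\norm{T_i\xi}_2^2\geq1-\varepsilon$. For each $x$ choose an
  index $i(x)$ maximizing $(T_i\xi)(x)$, and let $\xi_i$ be the
  restriction of $\xi$ to $\{x:i(x)=i\}$. Since
  $\sum_i(T_i\xi)(x)^2\leq\xi(x)(T_{i(x)}\xi)(x)$, we get
  $\sum_i\langle T_i\xi,\xi_i\rangle\geq1-\varepsilon$. The entries of
  $T_i$ and of $\xi-\xi_i$ are nonnegative, whence
  \begin{equation}
    0\leq\sum_i\langle T_i(\xi-\xi_i),\xi-\xi_i\rangle
    \leq1-2(1-\varepsilon)+\sum_i\langle T_i\xi_i,\xi_i\rangle.
  \end{equation}
  As $\sum_i\norm{\xi_i}_2^2=1$, some $T_i$ has norm at least
  $1-2\varepsilon$, which completes the inductive step.
\end{proof}

\section{Markings in Helly graphs}
\label{sec:markings}

In this section $X$ is a Helly graph, identified with its set of
vertices, in which all degrees are at most $D\geq1$. Balls have
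nonnegative integer radii, so $B(a,\alpha)$ meets $B(b,\beta)$ exactly
when $d(a,b)\leq\alpha+\beta$. We write
\begin{equation}
  B_p(a)=B(a,d(a,p)),\qquad e_p(a,b)=d(a,p)+d(p,b)-d(a,b).
\end{equation}
We will define two kinds of configurations around a vertex $p$. Both
have size bounded in terms of $D$, and both survive suitable moves
of~$p$.

A \emph{flag of depth $j\geq0$ at $p$} is a sequence of vertices
$(a_1,b_1,\dots,a_j,b_j;c)$ such that for every $i\leq j$
\begin{enumerate}
\item $a_i\ne p$ and $e_p(a_i,b_i)=0$,
\item the vertices $a_{i+1},\dots,a_j$ and $c$ lie in
  $B_p(a_i)\cap B_p(b_i)$.
\end{enumerate}
The vertex $c$ is the \emph{target} of the flag.

\begin{lemma}
  \label{lem:flags}
  A flag $(a_1,b_1,\dots,a_j,b_j;c)$ at $p$ has depth $j\leq D$. It is
  also a flag at every vertex lying in all the balls $B_p(a_i)$ and
  $B_p(b_i)$.
\end{lemma}

\begin{proof}
  Fix $i\leq j$ and consider the balls $B(p,1)$, $B(a_i,d(a_i,p)-1)$,
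  and $B_p(a_k)$, $B_p(b_k)$ for $k<i$. The first two meet, and the
  others contain both $p$ and $a_i$. Hence they have a common vertex
  $q_i$, which is a neighbor of $p$. Since $e_p(a_i,b_i)=0$, we have
  $q_i\notin B_p(b_i)$, whereas $q_k\in B_p(b_i)$ for $k>i$. Thus
  $q_1,\dots,q_j$ are distinct, and $j\leq D$.

  If $q\in B_p(a_i)\cap B_p(b_i)$, then $e_p(a_i,b_i)=0$ forces
  $d(a_i,q)=d(a_i,p)$ and $d(b_i,q)=d(b_i,p)$. This gives the second
  claim.
\end{proof}

A sequence of vertices $c_1,\dots,c_m$ is \emph{independent at $p$} if
for every $k\in\{2,\dots,m\}$ there is a neighbor $q$ of $p$ such that
\begin{equation}
  \label{eq:independent}
  d(c_k,q)-d(c_k,p)>d(c_i,q)-d(c_i,p)\qquad\text{for all }i<k.
\end{equation}
In this case the sum of $\max_{i\leq k}(d(c_i,q)-d(c_i,p))$ over all
neighbors $q$ of $p$ is an integer in $[-D,D]$ which strictly
increases with $k$. Hence $m\leq2D+1$.

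A \emph{marking of type $(j,m)$ at $p$} is a sequence $\mu$ of
$m\geq1$ flags of depth $j$ at $p$, whose targets are independent at
$p$. The number of possible types is at most
\begin{equation}
  \label{eq:M}
  M=(D+1)(2D+1).
\end{equation}
The \emph{entries} of $\mu$ are all the vertices occurring in its
flags, targets included. We say that a vertex $q$ is \emph{free} for
$\mu$ if it is not an entry, and
\begin{equation}
  \label{eq:free}
  e_q(c,c')\geq2,\qquad e_q(c,b)\geq1
\end{equation}
for all targets $c,c'$ and all entries $b$. Finally, $N(\mu,q)$
denotes the set of neighbors of $q$ which are closer than $q$ to every
target of $\mu$.

The next lemma describes how to move a free vertex. It is essential
that the move depends on the marking only through the set $N(\mu,p)$.

\begin{lemma}
  \label{lem:step}
  There is a partial function $\nu(p,N)$ such that, whenever $\mu$ is a
  marking at $p$ and $p$ is free for $\mu$, the vertex
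  $p'=\nu(p,N(\mu,p))$ is defined and satisfies the following.
  \begin{enumerate}
  \item We have $p'\in N(\mu,p)$, and $d(b,p')\leq d(b,p)$ for all
    entries $b$ of $\mu$. In particular, the flags of $\mu$ are flags
    at $p'$.
  \item If $p'$ is free for $\mu$, then $\mu$ is a marking at $p'$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The set $N=N(\mu,p)$ is the intersection of $B(p,1)$ and the balls
  $B(c,d(c,p)-1)$, where $c$ runs over the targets. These balls meet
  pairwise by \eqref{eq:free}. They still meet pairwise after we add
  all the balls which contain $p$ and meet $N$. Hence the set
  \begin{equation}
    N\cap\bigcap\{B: B\text{ is a ball},\ p\in B,\ B\cap N\ne\emptyset\}
  \end{equation}
  is nonempty. It depends only on $p$ and $N$, and we choose
  $\nu(p,N)$ in it. If $b$ is an entry, then by \eqref{eq:free} the
  ball $B_p(b)$ meets each of the balls defining $N$. By the Helly
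  property it meets $N$, so it contains $p'$. Together with
  Lemma~\ref{lem:flags}, this proves (1).

  For (2) we need to show that the targets $c_1,\dots,c_m$ are
  independent at $p'$. Fix $k\geq2$, take $q$ as in
  \eqref{eq:independent}, and put $\eta=d(c_k,q)-d(c_k,p)\in\{0,1\}$.
  Since $p'\in N$, we have
  \begin{equation}
    \label{eq:witness}
    d(c_k,q)=d(c_k,p')+\eta+1,\qquad
    d(c_i,q)\leq d(c_i,p')+\eta\quad\text{for }i<k.
  \end{equation}
  Consider the balls $B(q,1)$, $B(p',1)$, and
  $B(c_i,d(c_i,p')+\eta-1)$ for $i<k$. The first two contain $p$. The
  remaining ones have nonnegative radii and meet each other, because
  $p'$ is free. They clearly meet $B(p',1)$, and they meet $B(q,1)$ by
  \eqref{eq:witness}. A common vertex $q'$ of all these balls satisfies
  \begin{equation}
    d(c_k,q')-d(c_k,p')\geq\eta>d(c_i,q')-d(c_i,p')
    \qquad\text{for all }i<k.
  \end{equation}
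  In particular $q'\ne p'$, so $q'$ is the required neighbor of $p'$.
\end{proof}

When the vertex is no longer free, either an entry is within reach or
the depth can be increased.

\begin{lemma}
  \label{lem:stuck}
  Let $\mu$ be a finite sequence of flags of depth $j$ at $p$, and
  suppose that $p$ is not free for $\mu$. Then there is $p'\in B(p,1)$,
  with $d(b,p')\leq d(b,p)$ for all entries $b$, such that one of the
  following holds.
  \begin{enumerate}
  \item The vertex $p'$ is an entry of $\mu$.
  \item We have $j<D$, and there are entries
    $a_1,b_1,\dots,a_{j+1},b_{j+1}$ of $\mu$ such that
    $(a_1,b_1,\dots,a_{j+1},b_{j+1};z)$ is a flag at $p'$ for every $z$
    in the nonempty set
    \begin{equation}
      \label{eq:Z}
      Z=\bigcap_{i\leq j+1}\bigl(B_{p'}(a_i)\cap B_{p'}(b_i)\bigr).
    \end{equation}
  \end{enumerate}
\end{lemma}

\begin{proof}
  If $p$ is an entry, take $p'=p$. Assume that it is not. If
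  $e_p(c,b)=0$ for some target $c$ and some entry $b$, again take
  $p'=p$. Otherwise the second inequality in \eqref{eq:free} holds at
  $p$ for all targets and entries, so there are two targets $c$ and $b$
  with $e_p(c,b)=1$. The balls $B(p,1)$, $B(c,d(c,p)-1)$, and $B_p(v)$,
  where $v$ runs over the entries, then meet pairwise, and we let $p'$
  be a common vertex.

  In both cases $e_{p'}(c,b)=0$, and by Lemma~\ref{lem:flags} the flags
  of $\mu$ are flags at $p'$. If $p'$ is not an entry, take a flag
  $(a_1,b_1,\dots,a_j,b_j;c)$ of $\mu$ with target $c$, and put
  $a_{j+1}=c$ and $b_{j+1}=b$. Every $z\in Z$ completes this sequence
  to a flag at $p'$. Since $p'\in Z$, Lemma~\ref{lem:flags} gives
  $j+1\leq D$.
\end{proof}

\section{Property RD for Helly groups}
\label{sec:helly}

We can now state the main theorem. Its proof occupies most of this
section.

\begin{theorem}
  \label{thm:main}
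  Let a group $G$ with a length $\ell$ act by automorphisms on a Helly
  graph $X$ of bounded degree, and let $o\in X$ satisfy
  $d(o,go)\leq\ell(g)$ for all $g\in G$. Suppose that there are $C,s>0$
  such that
  \begin{equation}
    \label{eq:stabilizers}
    \norm{\phi}_{op}\leq C(1+\ell(\phi)+d(o,p))^s\norm{\phi}_2
  \end{equation}
  for every $p\in X$ and every finitely supported function $\phi$ on
  $G_p$. Then $G$ has property RD with respect to $\ell$.
\end{theorem}

Let $D\geq1$ bound the degrees in $X$, let $M$ be given by
\eqref{eq:M}, and put $L=2^M$. Fix an admissible function $f$, let $F$
be the set \eqref{eq:F}, and put
\begin{equation}
  R=L(1+\lceil\ell(f)\rceil),\qquad\rho=2^DR.
\end{equation}
Thus $d(o,xo)\leq\ell(x)\leq R$ for $x\in F$.

We first define the sets $S(\gamma)$. In every nonempty finite set
$Z\subseteq X$ choose a vertex $z(Z)$. For a path
$\gamma=(x_0,\dots,x_k)$ let $S_0(\gamma)=\{x_0o,\dots,x_ko\}$. Let
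$S_{j+1}(\gamma)$ consist of $S_j(\gamma)$ and all the vertices
\begin{equation}
  x_i\,z(x_i^{-1}Z)\in Z,
\end{equation}
where $0\leq i\leq k$, and $Z$ is a nonempty intersection of $2D$
balls, not necessarily distinct, with centers in $S_j(\gamma)$ and
radii at most $\rho$. Put $S(\gamma)=S_D(\gamma)$.

By construction, $S_j(g\gamma)=gS_j(\gamma)$. Moreover, $S_j(\gamma)$
depends only on the set of entries of $\gamma$, and grows with this
set. For $k\leq L$ we have
\begin{equation}
  \label{eq:size}
  \abs{S_{j+1}(\gamma)}\leq\abs{S_j(\gamma)}
  +(L+1)\bigl((\rho+1)\abs{S_j(\gamma)}\bigr)^{2D},
\end{equation}
so $\abs{S(\gamma)}$ is bounded by a polynomial in $R$ which depends
only on $D$. If the entries of $\gamma$ lie in $F$, then
$S(\gamma)\subseteq B(o,R+D\rho)$.

In the rest of the proof all bundles are nonempty and consist of paths
with entries in $F$. We say that a pair $(\Omega,p)$ has \emph{type
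$(j,m)$} if for every $\gamma\in\Omega$ there is a marking of type
$(j,m)$ at $p$ with all entries in $S_j(\gamma)\cap B(p,2^jR)$.

\begin{lemma}
  \label{lem:round}
  Put $E=16(D+1)(\rho+1)^3$. If $(\Omega,p)$ has type $(j,m)$ and
  $\Omega$ has length $k$, then there is a pair $(\Omega',p')$
  satisfying one of the following.
  \begin{enumerate}
  \item The bundle $\Omega'$ has length $k$,
    $\norm{\Omega'}\geq\norm{\Omega}/E$, and $p'\in S(\gamma)$ for all
    $\gamma\in\Omega'$.
  \item The bundle $\Omega'$ has length $k$,
    $\norm{\Omega'}\geq\norm{\Omega}/E$, and $(\Omega',p')$ has type
    $(j+1,1)$.
  \item The bundle $\Omega'$ has length $2k$,
    $\norm{\Omega'}\geq\norm{\Omega}^2/E$, and $(\Omega',p')$ has type
    $(j,m+1)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For every $\gamma\in\Omega$ choose a marking $\mu_\gamma$ as in the
  definition of the type. This choice, and all later ones, are made in
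  the same way for a path and its reverse. Put $p_0(\gamma)=p$, and as
  long as $p_t(\gamma)$ is free for $\mu_\gamma$, define
  \begin{equation}
    N_t(\gamma)=N(\mu_\gamma,p_t(\gamma)),\qquad
    p_{t+1}(\gamma)=\nu(p_t(\gamma),N_t(\gamma)).
  \end{equation}
  By Lemma~\ref{lem:step} and induction, $\mu_\gamma$ is a marking at
  each free $p_t(\gamma)$, its flags are flags at every $p_t(\gamma)$,
  and its entries stay in $B(p_t(\gamma),2^jR)$. The distance to the
  targets drops at each step, so we reach a vertex which is not free
  at some time $\tau(\gamma)\leq\rho$.

  By the triangle inequality, for some $\tau$ the paths with
  $\tau(\gamma)=\tau$ form a bundle of norm at least
  $\norm{\Omega}/(\rho+1)$. For $t\leq\tau$, let $\mathcal P_t$ be the
  partition of this bundle according to the sequence
  $(N_0(\gamma),\dots,N_{t-1}(\gamma))$. The vertex $p_t(\gamma)$ is
  constant on each part of $\mathcal P_t$. We apply
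  Lemma~\ref{lem:splitting} to these partitions.

  Suppose that its second alternative holds for
  $\Theta\in\mathcal P_t$. Put $\Omega'=\Theta^\times$, and let $p'$ be
  the value of $p_t$ on $\Theta$. Then
  $\norm{\Omega'}\geq\norm{\Omega}^2/E$. A path in $\Omega'$ is a
  concatenation of two paths of $\Theta$ with different sets $N_t$.
  Name them $\gamma$ and $\gamma'$ in such a way that there exists
  $q\in N_t(\gamma)\setminus N_t(\gamma')$. The neighbor $q$ of $p'$ is
  closer than $p'$ to all the targets of $\mu_\gamma$, but not to the
  target of some flag of $\mu_{\gamma'}$. Appending this flag to
  $\mu_\gamma$, we obtain a marking of type $(j,m+1)$ at $p'$. Its
  entries lie in $B(p',2^jR)$ and in $S_j(\gamma)\cup S_j(\gamma')$,
  which is contained in the set $S_j$ of the concatenation. Thus (3)
  holds.

  Otherwise, some $\Theta\in\mathcal P_\tau$ has
  $\norm{\Theta}\geq\norm{\Omega}/(2\rho+2)$. For each
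  $\gamma\in\Theta$ apply Lemma~\ref{lem:stuck} to $\mu_\gamma$ at the
  common vertex $p_\tau$. There are at most $D+1$ possibilities for the
  resulting vertex $p'$, and two for the conclusion. Both are therefore
  constant on a bundle $\Omega'\subseteq\Theta$ with
  $\norm{\Omega'}\geq\norm{\Theta}/(2D+2)\geq\norm{\Omega}/E$. If $p'$
  is an entry of $\mu_\gamma$ for all $\gamma\in\Omega'$, we get (1).
  In the other case, for $\gamma\in\Omega'$ the set \eqref{eq:Z} is an
  intersection of $2j+2\leq2D$ balls with centers in $S_j(\gamma)$ and
  radii at most $2^jR$. Hence it contains a vertex
  $z\in S_{j+1}(\gamma)$. It also contains $p'$, so
  $d(z,p')\leq2^{j+1}R$. The flag of depth $j+1$ with target $z$ is a
  marking of type $(j+1,1)$ at $p'$, and (2) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\Omega_0$ be the bundle of all paths of length $1$ in $F$, and
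  put $\lambda=\norm{\Omega_0}=\lambda_L(f)$. The pair $(\Omega_0,o)$
  has type $(0,1)$, as a path $(x_0,x_1)$ is marked by the flag of
  depth $0$ with target $x_0o$. Starting from this pair, apply
  Lemma~\ref{lem:round} until its first conclusion occurs. The other
  two conclusions increase the type lexicographically, so this takes at
  most $M$ applications. By induction, the bundle obtained after $i$
  applications has length $k\leq2^i$ and norm at least
  $(\lambda/E^i)^k$.

  We end up with a bundle $\Omega$ of length $k\leq L$, and a vertex
  $p$ lying in $S(\gamma)$ for all $\gamma\in\Omega$. In particular
  $d(o,p)\leq R+D\rho$. By \eqref{eq:size} and \eqref{eq:stabilizers},
  Proposition~\ref{prop:section} applies with $n$ and $\kappa$ bounded
  by polynomials in $R$ which do not depend on $f$. It gives
  \begin{equation}
    \lambda^k\leq E^{ML}\norm{\Omega}\leq E^{ML}\kappa n\norm{f^k}_2.
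  \end{equation}
  The factor $E^{ML}\kappa n$ is bounded by a fixed polynomial in
  $\ell(f)$, and Lemma~\ref{lem:reduction} finishes the proof.
\end{proof}

If the stabilizers have bounded order, then \eqref{eq:stabilizers}
follows from the Cauchy--Schwarz inequality. For cocompact actions we
obtain a characterization.

\begin{corollary}
  \label{cor:cocompact}
  Let a finitely generated group $G$ act cocompactly on a locally
  finite Helly graph $X$, and let $o\in X$. Then $G$ has property RD if
  and only if $G_o$ has property RD with respect to the restriction of
  a word-length of $G$. In particular, every Helly group has
  property~RD.
\end{corollary}

\begin{proof}
  Necessity is clear. For the converse, note that $X$ has bounded
  degree, and that a suitable multiple $\ell$ of a word-length
  satisfies $d(o,go)\leq\ell(g)$. Let $Y$ be a finite set of orbit
  representatives containing $o$. For $y\in Y$ the group $G_y\cap G_o$
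  has finite index in $G_y$, by local finiteness. Splitting a function
  on $G_y$ along the cosets of this subgroup, we see that $G_y$ has
  property RD with respect to $\ell$.

  Choose a finite set $\Sigma\subseteq G$ such that $\Sigma Y$ contains
  all neighbors of vertices of $Y$. By induction on $d(o,p)$, every
  vertex $p$ equals $gy$, where $y\in Y$ and $g$ is a product of
  $d(o,p)$ elements of $\Sigma$. Conjugation by $g$ identifies $G_y$
  with $G_p$ and changes lengths by at most $2\ell(g)$. This yields
  \eqref{eq:stabilizers}.
\end{proof}

\section{Garside groups of infinite type}
\label{sec:garside}

By a \emph{Garside structure of bounded height} on $G$ we mean a
left-invariant lattice order $\leq$, together with an element
$\Delta\geq1$, such that
\begin{enumerate}
\item $x\leq y$ if and only if $x\Delta\leq y\Delta$,
\item every $x\in G$ satisfies $\Delta^{-n}\leq x\leq\Delta^n$ for some
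  integer $n\geq0$,
\item for some $h$, every chain in the interval $[1,\Delta]$ has at
  most $h+1$ elements.
\end{enumerate}
The least $n$ in (2) defines a length $\ell_\Delta$. The interval
$[1,\Delta]$ may be infinite, and then the associated graph is not
locally finite, so Theorem~\ref{thm:main} does not apply. However,
chains in this interval can take over the role of markings.

\begin{theorem}
  \label{thm:garside}
  A group with a Garside structure of bounded height has property RD
  with respect to $\ell_\Delta$. Consequently, all its finitely
  generated subgroups have property RD.
\end{theorem}

\begin{proof}
  Put $L=2^{h+1}$, fix an admissible $f$, and let
  $R=L(1+\ell_\Delta(f))$. The set $F$ from \eqref{eq:F} is contained
  in $[\Delta^{-R},\Delta^R]$, and again we use only nonempty bundles
  of paths in $F$. Let $J(\gamma)$ be the join of the entries of a path
  $\gamma$. For $p\leq\Delta^R$, say that $(\Omega,p)$ has \emph{rank
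  $m$} if every $\gamma\in\Omega$ satisfies $J(\gamma)\leq p$ and has
  entries $y_1,\dots,y_m$ with
  \begin{equation}
    \label{eq:rank}
    y_i\nleq p\Delta^{-1}\vee y_1\vee\dots\vee y_{i-1}
    \qquad\text{for }i=1,\dots,m.
  \end{equation}
  The successive joins form a chain of $m+1$ elements in
  $[p\Delta^{-1},p]$, which is a translate of $[1,\Delta]$. Hence
  $m\leq h$. The pair $(\Omega_0,\Delta^R)$ has rank $0$.

  Given $(\Omega,p)$ of rank $m$, put
  $p_t(\gamma)=J(\gamma)\vee p\Delta^{-t}$ for $0\leq t\leq2R$. Then
  $p_0(\gamma)=p$, $p_{2R}(\gamma)=J(\gamma)$, and
  \begin{equation}
    \label{eq:descent}
    p_t(\gamma)=p_{t+1}(\gamma)\vee p\Delta^{-t},\qquad
    p_{t+1}(\gamma)=J(\gamma)\vee p_t(\gamma)\Delta^{-1}.
  \end{equation}
  By the first equality, the partitions $\mathcal P_t$ of $\Omega$
  according to the value of $p_t$ are successively finer. Apply
  Lemma~\ref{lem:splitting} to them.

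  Suppose that its second alternative holds for
  $\Theta\in\mathcal P_t$, and let $q\leq p$ be the value of $p_t$ on
  $\Theta$. All entries of paths in $\Theta$ lie below $q$, and
  \eqref{eq:rank} remains true with $q$ in place of $p$. By the second
  equality in \eqref{eq:descent}, the two halves of a path in
  $\Theta^\times$ can be named $\gamma$ and $\gamma'$ in such a way that
  $J(\gamma')\nleq J(\gamma)\vee q\Delta^{-1}$. Some entry of $\gamma'$
  therefore extends the sequence $y_1,\dots,y_m$ of $\gamma$. Thus
  $(\Theta^\times,q)$ has rank $m+1$, and
  $\norm{\Theta^\times}\geq\norm{\Omega}^2/(32R)$.

  Starting from $(\Omega_0,\Delta^R)$, this can happen at most $h$
  times before the first alternative occurs. We then obtain a bundle
  $\Theta$ of length $k\leq2^h$ on which $J$ is constant, and whose norm
  is at least $(\lambda_L(f)/(32R)^{h+1})^k$. Apply
  Proposition~\ref{prop:section} to the action of $G$ on itself, with
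  $S(\gamma)=\{J(\gamma)\}$ and $\kappa=n=1$. We get
  \begin{equation}
    \lambda_L(f)^k\leq(32R)^{(h+1)L}\norm{f^k}_2,
  \end{equation}
  and Lemma~\ref{lem:reduction} applies.
\end{proof}

\begin{corollary}
  \label{cor:artin}
  Weak Garside groups of finite type, and Artin groups of spherical,
  Euclidean, or FC type, have property RD.
\end{corollary}

\begin{proof}
  Weak Garside groups of finite type and Artin groups of type FC, which
  include the spherical ones, are Helly by \cite[Main Theorem]{HO}, so
  Corollary~\ref{cor:cocompact} applies to them. By the first three
  main theorems of McCammond and Sulway \cite{MS}, every irreducible
  Euclidean Artin group embeds in a group with a Garside structure,
  possibly of infinite type. Its interval $[1,\Delta]$ is graded by
  positive weights bounded away from zero, so it has bounded height,
  and Theorem~\ref{thm:garside} applies. The reducible case follows,
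  since property RD passes to direct products \cite{Jolissaint}.
\end{proof}

\section{Final remarks}
\label{sec:final-remarks}

If $N$ is normal in $G$ and $G/N$ is a Helly group, then
Corollary~\ref{cor:cocompact} gives the same criterion as
\cite[Theorem 4.1]{Garncarek}, except that property RD for the
quotient is now proved rather than assumed. In general the stabilizer
$G_o$ is only commensurated, and there is no quotient group. As in
\cite{Garncarek}, the restricted length cannot be replaced by a
word-length of the subgroup. Indeed, the Baumslag--Solitar group
$BS(1,2)$ acts cocompactly, with cyclic stabilizers, on the trivalent
tree, which is a Helly graph. Yet it is amenable and has exponential
growth, so it fails property RD by
\cite[Corollary 3.1.8]{Jolissaint}. Other results deducing property RD
from that of subgroups can be found in \cite{DS} for relatively
hyperbolic groups, and in \cite{CG} for graphs of groups.

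Several steps of the proof have predecessors. The sets $S(\gamma)$
play the role of the polynomially large sets attached to pairs of
points in \cite{CR} and \cite{Sapir}, but we impose no intersection
condition on triangles. Passing from an operator $T$ to $T^*T$, and
treating the diagonal and off-diagonal terms separately, is the key to
the $\widetilde A_2$ case in \cite{RRS} and \cite{LafforgueRD}.
Lemma~\ref{lem:splitting} is a form of this device which can be
iterated. The move in Lemma~\ref{lem:step} is related to the normal
clique-paths of \cite{Helly}, and the bound on the depth of flags was
suggested by the combinatorial dimension of Dress \cite{Dress}. The
exponent we obtain is very large, and we have made no attempt to
optimize it.

Some finiteness assumption on $X$ is necessary, since every group acts
freely on a complete graph, which is Helly. We also used discreteness
in an essential way, as each disagreement between two paths increases
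a bounded integer. In an injective metric space, the continuous
counterpart of a Helly graph, or in a CAT(0) space, two paths may
disagree by an arbitrarily small amount, and our argument gives no
bound on the number of concatenations. This leaves the following
question, whose second part is listed in \cite{Chatterji}.

\begin{problem}
  Does every group acting properly and cocompactly on a proper
  injective metric space have property RD? Does every CAT(0) group?
\end{problem}

\end{document}
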